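\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Hypothesis}{Hypothesis}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\En{\mathcal E}
\def\Ly{\mathcal L}
\def\Du{\mathcal D}
\def\eps{\varepsilon}

\title{Nonequilibrium steady states of semilinear stochastic wave equations coupled to two heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nonlinear wave equation on an interval, with a Langevin heat bath at each end, has a unique stationary state, which attracts every solution exponentially fast. The temperatures and frictions are arbitrary, the potential is any confining polynomial of degree at least four, and there is no ultraviolet cutoff. Solutions have infinite energy, the dynamics is Hamiltonian in the interior, and the transition semigroup is in general not strong Feller. The proof combines a regularizing effect along the energy space, obtained from an adapted boundary control, with an a priori estimate along characteristics. For reflectionless baths at different temperatures we also show that the interaction lowers the heat current by a finite, strictly positive amount.
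\end{abstract}

\section{Introduction}

We construct the nonequilibrium steady state of a nonlinear field placed between two heat baths. The equation is
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\partial_t^2u=\partial_\xi^2u-V'(u),\qquad t>0,\ \xi\in(0,1),\\[2pt]
\partial_\xi u(t,0)=\gamma_0\,\partial_tu(t,0)-\sqrt{2\gamma_0T_0}\,\dot W_0(t),\\[2pt]
-\partial_\xi u(t,1)=\gamma_1\,\partial_tu(t,1)-\sqrt{2\gamma_1T_1}\,\dot W_1(t).
\end{array}\right.
\end{equation}
Here $W_0,W_1$ are independent real Brownian motions, $T_0,T_1$ are the temperatures, $\gamma_0,\gamma_1$ are the frictions, and $V$ is a confining polynomial, for instance $(u^2-1)^2$. Other lengths of the interval reduce to this one by scaling.

Our main result (Theorem \ref{main}) is that the transition semigroup $(P_t)$ of \eqref{eq} has exactly one invariant probability measure $\mu$, and that
\[
|P_t\Phi(x)-\mu(\Phi)|\le C(1+\|x\|)^Ce^{-\lambda t}
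\]
for every initial state $x$ and every $1$-Lipschitz observable $\Phi$. Theorem \ref{current} describes $\mu$. It is the Gibbs measure if $T_0=T_1$. Otherwise it is singular with respect to all Gibbs measures and carries a current from the hot to the cold bath. When $\gamma_0=\gamma_1=1$, the current measured with time resolution $1/N$ is
\[
c\,(T_0-T_1)N-\mathcal J+O(N^{-1/2}),\qquad\text{where }(T_0-T_1)\,\mathcal J>0 .
\]
The first term is the current of a free string. So the potential acts as a strictly positive thermal resistance, at any distance from equilibrium.

For finite chains of anharmonic oscillators, steady states were constructed by Eckmann, Pillet and Rey-Bellet \cite{EPR1}. Uniqueness, positivity of the entropy production and exponential convergence are in \cite{EPR2,RT02}. Rey-Bellet and Thomas \cite{RT05} began the corresponding study for a nonlinear wave equation. They proved global existence at low regularity, and invariance of the Gibbs measure at equal temperatures. At different temperatures, stationary states have been obtained for the linear equation \cite{TW,Th} and for nonlinear equations with an ultraviolet cutoff \cite{WT}. To our knowledge, neither existence nor uniqueness was known without a cutoff for any nonlinear wave equation driven only by finitely many heat baths at different temperatures.

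There is a larger literature on wave equations damped in the interior. Exponential mixing is known for solutions of finite energy, also with localized damping or degenerate noise \cite{Ma,LWXZZ,LL}. Solutions of infinite energy are treated in \cite{To1,To2}, where the invariant measure is an explicit Gibbs measure, and in \cite{FT} for a cubic nonlinearity. In these three papers damping and noise act on the whole domain. In \eqref{eq} they act at two points, the energy is infinite, and no formula for $\mu$ is available.

Our starting point is an idea of Masiero and Priola \cite{MP}, who used it to prove pathwise uniqueness for wave equations with H\"older drift. They work with two spaces $K\subset H$. The solution lives in $H$, where the strong Feller property fails, but the nonlinear term evolves in the energy space $K$. The wave equation is exactly controllable in $K$, so the semigroup regularizes along $K$, with bounds given by the energy of a control. We prove such a bound for the nonlinear semigroup with boundary noise (Proposition \ref{smooth}), and observe that what lies outside $K$ evolves linearly and decays. Regularity along $K$ was applied to ergodicity, for space-time white noise, in \cite{To1}.

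Section 2 fixes the setting and Section 3 gives examples. In Section 4 we build a Lyapunov function by splitting a state into an element of $K$ and a rough remainder. The main estimate, Lemma \ref{key}, shows that the remainder does little work on the finite energy part, whatever the degree of $V$. In Section 5 we construct the control by solving the equation with $\xi$ as the evolution variable. This control uses the future of the solution, but only outside the forward light cone of the point where it acts. It is therefore adapted to the noise that it modifies, and the Girsanov theorem applies. Sections 6 and 7 contain the two theorems. A fluctuation inequality needed in Section 7 is proved in the Appendix.

\begin{remark}{\em
The baths in \cite{RT05,WT,Th} are not the same as ours. They are coupled to a ring through auxiliary Ornstein--Uhlenbeck variables and damp high frequencies much more weakly. We settle the problem for Langevin baths at the ends. Our proof does not cover that weaker coupling.}
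\end{remark}

\section{Notations and preliminary results}

The following assumption is in force throughout.

\begin{Hypothesis}\label{hyp}
$V$ is a real polynomial of even degree $p+1\ge4$ with positive leading coefficient, and $\gamma_0,\gamma_1,T_0,T_1>0$.
\end{Hypothesis}

We add a constant so that $V\ge1$. Then $V(s)$ is comparable to $1+|s|^{p+1}$. Set
\[
F=V',\quad \kappa=\frac1{p+1},\quad r_i=\frac{1-\gamma_i}{1+\gamma_i},\quad r=r_0r_1,\quad \sigma_i=\Big(\frac{T_i(1-r_i^2)}2\Big)^{1/2},
\]
and fix $\alpha\in[\frac12-\frac\kappa4,\frac12)$ and $\theta\in(|r|^{1/2},1)$. We write $\Box=\partial_t^2-\partial_\xi^2$ and $\partial u=(\partial_tu,\partial_\xi u)$.

The \emph{state} of a function $u$ at time $t$ is the pair $(u(t,\cdot),\int_0^\cdot\partial_tu(t,\xi)d\xi)$. Let $H_0$ be the space of pairs $x=(x_1,x_2)$ of continuous functions on $[0,1]$ with $x_2(0)=0$, with the supremum norm $|x|$. Let $H\subset H_0$ consist of the $\alpha$-H\"older pairs, with H\"older norm $\|x\|$. Let $K\subset H$ consist of the $H^1$ pairs, with norm $|x|_K$. \emph{The state space is $H$, with the topology of $H_0$.} H\"older balls are then compact. The energy of $k\in K$ is
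\[
\En(k)=\int_0^1\big(\tfrac12(k_1')^2+\tfrac12(k_2')^2+V(k_1)\big)d\xi .
\]
Differentiating $|k_1|^{(p+3)/2}$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{GN}
|k_1|_\infty^{(p+3)/2}+|k|_K^2\le C\En(k).
\end{equation}
In the variables $R^\pm=\partial_tu\mp\partial_\xi u$, equation \eqref{eq} reads
\begin{equation}\label{riem}
(\partial_t\pm\partial_\xi)R^\pm=-F(u),\quad R^+=r_0R^-+2\sigma_0\dot W_0\ \text{ at }\xi=0,\quad R^-=r_1R^++2\sigma_1\dot W_1\ \text{ at }\xi=1 .
\end{equation}

Let $x\in H_0$ and let $W=(W_0,W_1)$ be a continuous path starting at $0$. The \emph{profiles} of $x$ are $f(-\xi)=\frac12(x_1-x_2)(\xi)$ and $g(\xi)=\frac12(x_1+x_2)(\xi)$, $\xi\in[0,1]$. Extend them by
\begin{equation}\label{prof}
\begin{aligned}
f(t)-f(0)&=r_0\big(g(t)-g(0)\big)+\sigma_0W_0(t),\\
g(t+1)-g(1)&=r_1\big(f(t-1)-f(-1)\big)+\sigma_1W_1(t),\qquad t\ge0 .
\end{aligned}
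\end{equation}
The \emph{free wave} with data $(x,W)$ is $\psi(t,\xi)=f(t-\xi)+g(t+\xi)$. It solves \eqref{eq} with $F=0$. For $W=0$ we denote its state by $S_tx$. In that case $f(t+2)-rf(t)$ and $g(t+2)-rg(t)$ are constant. Hence there is a bounded linear functional $\mathfrak c$ on $H_0$ such that
\begin{equation}\label{decay}
|S_tx-(\mathfrak c(x),0)|\le C\theta^t|x|,\quad\text{and likewise for the norms }\|\cdot\|\text{ and }|\cdot|_K .
\end{equation}

For locally bounded $G$, let $\Du G$ be the solution of $\Box\omega=G$ with zero initial state and with the boundary conditions of \eqref{eq} for $W=0$. Its state is $\int_0^tS_{t-s}(0,\int_0^\cdot G(s))ds\in K$. Integration along reflected characteristics gives
\begin{equation}\label{duh}
|\partial\Du G(t)|_\infty\le C\int_0^t|G(s)|_\infty ds,\qquad|\Du G(t)|_\infty\le\int_0^t(t-s)|G(s)|_\infty ds .
\end{equation}
A \emph{solution} of \eqref{eq} is a continuous function $u$ with $u=\psi-\Du F(u)$. Its state is denoted by $X_t=X_t(x,W)$. Picard iteration gives a unique maximal solution, which continues as long as it is bounded. It has the flow property and depends continuously on $(x,W)$ in the supremum norms. By finite speed of propagation,
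\begin{equation}\label{speed}
u(t,\xi)\ \text{depends only on $x$, on $W_1$, and on $W_0(s)$ for }s\le t-\xi .
\end{equation}
Proposition \ref{lyap} shows that solutions are global when $x\in H$ and $W$ is locally $\alpha$-H\"older. Thus $P_t\Phi(x)=\E\Phi(X_t(x,W))$ is a Feller semigroup on $H$.

A \emph{control} is a path $h\in H^1_{loc}([0,\infty);\R^2)$ with $h(0)=0$. A function $v$ with $\Box v$ locally bounded has \emph{finite energy} if its state is continuous in $K$. Its variables $R^\pm$ are then absolutely continuous along almost every characteristic and have $L^2_{loc}$ traces at $\xi=0,1$. This justifies the integrations by parts below. It also shows that the finite energy solutions of $\Box u=-F(u)$ are exactly the solutions of \eqref{eq} for which $x\in K$ and $W$ is a control.

We use three standard facts on Brownian motion. In the first two the time interval is finite and $\|\cdot\|_\alpha$ is the H\"older norm on it.
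\begin{itemize}
\item[(W1)] $\P(\|W-h\|_\alpha<\delta)>0$ for every control $h$ and every $\delta>0$.
\item[(W2)] (Borell \cite{Bo}.) Suppose $\P(\|W\|_\alpha\le R)\ge\frac12$. Then, with probability at least $1-e^{-s/2}$, there is a control $h$ with $\int|h'|^2\le s$ and $\|W-h\|_\alpha\le R$.
\item[(W3)] (\cite[Proposition 1]{Le} and Pinsker's inequality.) If $W_0$ is a Brownian motion and $h'$ is progressively measurable for the same filtration, the total variation distance between the laws of $W_0+h$ and $W_0$ is at most $\frac12(\E\int_0^\infty|h'|^2dt)^{1/2}$.
\end{itemize}

\section{Examples}

\subsection{A nonlinear segment in an infinite string}

Consider the Hamiltonian
\[
\frac12\int_\R m(\xi)\big((\partial_tu)^2+(\partial_\xi u)^2\big)d\xi+\int_0^1V(u)d\xi,
\]
where $m$ equals $\gamma_0$, $1$, $\gamma_1$ on $(-\infty,0)$, $[0,1]$, $(1,\infty)$. Put the left half-line in equilibrium at temperature $T_0$. This means that there, at time $0$, $\partial_tu$ and $\partial_\xi u$ are independent white noises of intensity $T_0/\gamma_0$. The incoming wave $R^+(t,0^-)=R^+(0,-t)$ is a white noise of intensity $2T_0/\gamma_0$. The transmission condition $\partial_\xi u(t,0^+)=\gamma_0\partial_\xi u(t,0^-)$ is then the first boundary condition in \eqref{eq}. The right half-line gives the second.

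This is the classical string model of a heat bath, which goes back to Lamb \cite{La}. Theorem \ref{main} therefore describes convergence to a steady state in a deterministic Hamiltonian system with random initial data. The case $\gamma_0=\gamma_1=1$ is a uniform string.

\subsection{A counterexample to the strong Feller property}

Let $B\subset H$ be the set of states whose sums of squared increments along the dyadic partitions are bounded. It is a proper linear subspace of $H$ and contains $K$. By \eqref{prof}, $X_t-S_tx\in B$ almost surely. Moreover $S_2x$ equals $rx$ up to a constant. So if $\gamma_0\ne1$ and $\gamma_1\ne1$, then $P_{2n}1_B=1_B$ for all $n$, and no $P_t$ is strong Feller. A similar obstruction is described in \cite{To1,To2}.

\section{A Lyapunov function for solutions of infinite energy}

We use a frequency splitting in the spirit of Bourgain \cite{Bou}. It is taken in the time variable, so that it does not interfere with the boundary.

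Fix a real Schwartz function $\chi$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put $\chi_M(t)=M\chi(Mt)$ and $\Pi_MG=G-\chi_M*G$. Convolutions and spectra always refer to $t$. The function $\ell_M=\Pi_M1_{\{t>0\}}$ satisfies
\begin{equation}\label{ell}
|\ell_M|_{L^1}=C/M,\qquad\Pi_MG=\partial_t(\ell_M*G).
\end{equation}
The spectrum of $\Pi_MG$ avoids $(-M,M)$. Any bounded $G$ whose spectrum avoids $(-M,M)$ satisfies $G=\Pi_{M/4}G$. Let $\mathcal A(\bar t)$ be the set of $1$-Lipschitz functions $a:[0,1]\to[0,\bar t]$.

\subsection{An estimate along the characteristics}

\begin{lemma}\label{key}
Let $E\ge1$, $N=E^{1-\kappa}$, $\eta=E^{\kappa-1/2}$ and $0<\bar t\le\tau$. Let $v$ be a finite energy solution of $\Box v=-F(v+\varphi)$ on $[0,\bar t]\times[0,1]$, where $\varphi$ is continuous and $|\varphi|\le\eta$. Assume that
\begin{equation}\label{boot}
Q(\bar t):=\max\Big\{\sup_{t\le\bar t}\En(v(t)),\ \sup_{a\in\mathcal A(\bar t)}\int_0^1V(v(a(\xi),\xi))d\xi,\ \sum_{i=0,1}\int_0^{\bar t}|\partial v(t,i)|^2dt\Big\}\le C_0E .
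\end{equation}
Put $D=F(v+\varphi)-F(v)$. Let $a\in\mathcal A(\bar t)$, and let $\tilde\varphi$ be continuous on $\R\times[0,1]$, with $|\tilde\varphi|\le\eta$ and with spectrum avoiding $(-N,N)$. Then
\begin{equation}\label{keyest}
\int_0^1\!\!\int_0^{\bar t}|\partial v|\,|D-F'(v)\varphi|\,dt\,d\xi+\Big|\int_0^1\!\!\int_0^{a(\xi)}\tilde\varphi\;\partial_tF(v)\,dt\,d\xi\Big|\le CE^{1-\kappa},
\end{equation}
where $C$ depends only on $V$, $\tau$ and $C_0$.
\end{lemma}

\begin{proof}
We have $|D-F'(v)\varphi|\lesssim\eta^2(1+|v|)^{p-2}$. By the Cauchy--Schwarz inequality and \eqref{GN}, the first term in \eqref{keyest} is at most
\[
C\eta^2E\,(1+|v|_\infty)^{(p-5)_+/2}\lesssim E^{2\kappa+(p-5)_+/(p+3)}\le E^{1-\kappa}.
\]
The second term takes three steps.

\emph{Step 1: a norm adapted to the characteristics.} Extend $v$ to all $t\in\R$, constant in time for $t\le0$ and for $t\ge\bar t$. For $M>0$ put
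\[
v_M=\chi_M*v,\qquad v^\sharp=1+|v|+|v_M|+M^{-1}|\partial_tv_M| .
\]
By \eqref{boot} and Minkowski's inequality,
\begin{equation}\label{graph}
\int_0^1v^\sharp(b(\xi),\xi)^{p+1}d\xi\lesssim E\quad\text{for every $1$-Lipschitz }b:[0,1]\to\R,
\end{equation}
uniformly in $M$. For a function $G$ on $\R\times[0,1]$ define
\[
|G|_*=\inf\big\{|m_+|_{L^1(\R)}+|m_-|_{L^1(\R)}:\ |G(t,\xi)|\le m_+(t-\xi)+m_-(t+\xi)\ \text{a.e.}\big\}.
\]
Convolution with an integrable kernel is bounded for this norm. Applying \eqref{graph} and H\"older's inequality on each characteristic, we get
\begin{equation}\label{star}
\iint(v^\sharp)^{p-1}|G|\lesssim E^{1-2\kappa}|G|_* .
\end{equation}
Set $n(M)=|\Pi_M\partial_tv|_*$. Since $\Pi_Mv=\ell_{M/4}*\Pi_M\partial_tv$, we also have $|\Pi_Mv|_*\lesssim n(M)/M$.

\emph{Step 2: we show that $n(N/4p)\lesssim E^{1/2}$.} Let $G=1_{[0,\bar t]}(t)F(v+\varphi)$ and
\[
\mathcal IG(t,\xi)=\frac12\int_0^\xi G(t-\xi+\xi',\xi')d\xi'+\frac12\int_\xi^1G(t+\xi-\xi',\xi')d\xi' .
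\]
The operator $\mathcal I$ commutes with convolutions in time, and $|\mathcal IG|_*\le|G|_{L^1}$.

Let $R^\pm=\partial_tv\mp\partial_\xi v$. On a line $t-\xi=\mathrm{const}$, the function $1_{[0,\bar t]}R^++\int_0^\xi G(t-\xi+\xi',\xi')d\xi'$ is piecewise constant. It is bounded by the sum of the values of $|R^+|$ where the line meets the sides $t=0$, $\xi=0$ and $t=\bar t$ of the rectangle. The analogous statement holds for $R^-$. Since $\partial_tv=\frac121_{[0,\bar t]}(R^++R^-)$, assumption \eqref{boot} gives $|\partial_tv+\mathcal IG|_*\lesssim E^{1/2}$. Therefore
\begin{equation}\label{n1}
n(M)\lesssim E^{1/2}+|\Pi_MG|_{L^1},\quad\text{and in particular }n(M)\lesssim E .
\end{equation}

Now write
\[
G=F(v)+1_{[0,\bar t]}D-1_{\{t<0\}}F(v(0))-1_{\{t>\bar t\}}F(v(\bar t)).
\]
Since $F$ has degree $p$, the spectrum of $F(v_M)$ lies in $[-2pM,2pM]$, and so $\Pi_{2pM}F(v_M)=0$. By \eqref{star},
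\[
|\Pi_{2pM}F(v)|_{L^1}\lesssim|F(v)-F(v_M)|_{L^1}\lesssim\iint(v^\sharp)^{p-1}|\Pi_Mv|\lesssim E^{1-2\kappa}\,n(M)/M .
\]
Also $|1_{[0,\bar t]}D|_{L^1}\lesssim\eta E^{1-2\kappa}\le E^{1/2}$. By \eqref{ell}, the last two terms of $G$ contribute at most $CE^{1-\kappa}/M$. So, when $M$ is comparable to $N$, \eqref{n1} gives
\[
n(2pM)\lesssim E^{1/2}+E^{-\kappa}n(M).
\]
We iterate this $p+1$ times, starting from $M=(2p)^{-p-1}N/4p$ and the bound $n(M)\lesssim E$. The claim follows.

\emph{Step 3.} Take $M=N/4p$. We have
\[
\partial_t\big(F(v)-F(v_M)\big)=F'(v)\,\Pi_M\partial_tv+\big(F'(v)-F'(v_M)\big)\partial_tv_M ,
\]
which is bounded by $C(v^\sharp)^{p-1}(|\Pi_M\partial_tv|+M|\Pi_Mv|)$. By \eqref{star} and Step 2, its contribution to \eqref{keyest} is at most $C\eta E^{1-2\kappa}E^{1/2}=CE^{1-\kappa}$.

The remaining integrand is $G_1=\tilde\varphi\,\partial_tF(v_M)$. It satisfies $|G_1|\lesssim\eta N(v^\sharp)^p$, and its spectrum avoids $(-N/2,N/2)$. Hence $G_1=\partial_t(\ell_{N/8}*G_1)$. We integrate in $t$ and apply \eqref{graph} to the time translates of the graphs $t=0$ and $t=a(\xi)$. The contribution is at most $C\eta E^{1-\kappa}$.
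\end{proof}

\subsection{Dissipation}

Let $A=8/\kappa$. For constants $\tau,C_\Ly,C_\Theta\ge1$ to be chosen, define
\begin{gather*}
\Ly(x)=\inf_{k\in K}\big\{\En(k)+C_\Ly\|x-k\|^A\big\},\\
\Theta(W)=C_\Theta\inf_h\Big\{1+\int_0^\tau|h'|^2dt+\|W-h\|_\alpha^A\Big\}.
\end{gather*}
The second infimum is over controls, and the H\"older norm is taken on $[0,\tau]$. Both infima may be restricted to countable dense sets, so $\Ly$ and $\Theta$ are Borel. By \eqref{GN},
\begin{equation}\label{Lbounds}
1\le\Ly(x)\le C(1+\|x\|)^A,\qquad\|x\|+|x_1|_\infty^{(p+3)/2}\le C\Ly(x).
\end{equation}

\begin{proposition}\label{lyap}
The constants can be chosen so that, for all $x\in H$ and $W\in C^\alpha([0,\tau];\R^2)$, the solution exists on $[0,\tau]$ and
\[
\Ly(X_\tau)\le\tfrac12\Ly(x)+\Theta(W),\qquad\sup_{t\le\tau}\Ly(X_t)\le C\big(\Ly(x)+\Theta(W)\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: splitting.} Write $x=k+z$ with $k\in K$, take any control $h$, and put
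\[
\nu=1+\|z\|+\|W-h\|_\alpha,\qquad E=\En(k)+C_2\Big(\int_0^\tau|h'|^2dt+\nu^A\Big).
\]
The large constant $C_2$ is chosen after $\tau$. Thus $E$ is large and $\nu\le E^{\kappa/8}$. In Steps 1--3, constants called $C$ do not depend on $\tau$ or $C_2$, and $o(E)$ denotes a quantity bounded by $C_\tau E^{1-\kappa/8}$.

Let $\psi$ be the free wave with data $(z,W-h)$. Its profiles have H\"older norm at most $C_\tau\nu$, and we extend them to $\R$ by constants. With $N,\eta$ as in Lemma \ref{key}, put $\varphi=\Pi_N\psi=\varphi_+(t-\xi)+\varphi_-(t+\xi)$. Then
\begin{equation}\label{split}
\begin{gathered}
|\psi-\varphi|\le C_\tau\nu,\qquad|\partial(\psi-\varphi)|\le C_\tau\nu N^{1-\alpha}\le C_\tau E^{\frac12-\frac\kappa8},\\
|\varphi_+|+|\varphi_-|\le C_\tau\nu N^{-\alpha}\le\eta .
\end{gathered}
\end{equation}
As long as $u$ exists, $v=u-\varphi$ has finite energy and solves $\Box v=-F(v+\varphi)$. Its boundary conditions are $\partial_\xi v=\gamma_0\partial_tv-j_0$ at $\xi=0$ and $-\partial_\xi v=\gamma_1\partial_tv-j_1$ at $\xi=1$, where $j$ comes from $h'$ and from $\partial(\psi-\varphi)$. By \eqref{split},
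\[
\En(v(0))\le E+o(E),\qquad|j|^2_{L^2(0,\tau)}\le CE/C_2+o(E).
\]

\emph{Step 2: the energy stays of order $E$.} Multiply $\Box v+F(v)=-D$ by $\partial_tv$ and integrate over $\{0\le t\le a(\xi)\}$, with $a\in\mathcal A(\bar t)$. Since $|a'|\le1$, the quadratic part of the flux through the graph of $a$ is nonnegative. Hence
\begin{multline}\label{energy}
\int_0^1V(v(a(\xi),\xi))d\xi+\sum_i\frac{\gamma_i}2\int_0^{a(i)}|\partial_tv(t,i)|^2dt\\
\le\En(v(0))+C|j|_{L^2}^2+\Big|\int_0^1\!\!\int_0^{a(\xi)}D\,\partial_tv\,dt\,d\xi\Big| .
\end{multline}
For constant $a$, the first term can be replaced by $\En(v(a))$.

So there is $C_1$, independent of $\tau$, with the following property. If $Q(\bar t)\le3C_1E$, then \eqref{energy} and Lemma \ref{key} give $Q(\bar t)\le C_1E+o(E)\le2C_1E$. The function $Q$ is continuous and $Q(0)\le2C_1E$. Therefore $Q\le2C_1E$ as long as $u$ exists. By \eqref{GN}, $u$ exists on $[0,\tau]$. The energy identity between times $t$ and $\tau$ also gives
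\begin{equation}\label{mono}
\En(v(\tau))\le\En(v(t))+CE/C_2+o(E),\qquad0\le t\le\tau .
\end{equation}

\emph{Step 3: the energy decreases.} We use the classical multiplier $m\partial_\xi v+\frac13v$, with $m=\xi-\frac12$ (cf.\ \cite{KZ}). Integration over $[0,\tau]\times[0,1]$ gives
\begin{multline*}
\iint\Big(\tfrac16(\partial_tv)^2+\tfrac56(\partial_\xi v)^2+\tfrac13vF(v)-V(v)\Big)+\frac12\sum_i\int_0^\tau V(v(t,i))dt\\
=\frac14\sum_i\int_0^\tau|\partial v(t,i)|^2dt+\frac13\int_0^\tau[v\partial_\xi v]_{\xi=0}^{\xi=1}dt
-\Big[\int_0^1(m\partial_\xi v+\tfrac v3)\partial_tv\,d\xi\Big]_{t=0}^{t=\tau}-\iint(m\partial_\xi v+\tfrac v3)D .
\end{multline*}
Since $p+1\ge4$, we have $\frac13vF(v)-V(v)\ge\frac16V(v)-C$. Write $I=\sum_i\int_0^\tau V(v(t,i))dt$. The first three terms on the right add up to at most $CE+\frac14I$.

In the last term, $\iint|vD|=o(E)$, and by \eqref{keyest} we may replace $mD\,\partial_\xi v$ with $m(\varphi_++\varphi_-)\partial_\xi F(v)$. Now
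\[
m\varphi_\pm\,\partial_\xi F(v)=\pm m(\partial_t\pm\partial_\xi)\big(\varphi_\pm F(v)\big)\mp m\varphi_\pm\,\partial_tF(v).
\]
After integration by parts, the first term contributes at most $C_\tau\eta(E+I)$. The second contributes $o(E)$, by \eqref{keyest} with $\tilde\varphi=m\varphi_\pm$. All the terms in $I$ are absorbed on the left. We obtain $\int_0^\tau\En(v(t))dt\le CE+o(E)$, and by \eqref{mono}
\[
\En(v(\tau))\le CE/\tau+CE/C_2+o(E)\le E/8,
\]
if first $\tau$ and then $C_2$ are large. We also take $\tau$ so large that $C\theta^\tau\le\frac14$ in \eqref{decay}.

\emph{Step 4: conclusion.} Let $z'$ be the state of $\psi-\mathfrak c(z)$ at time $\tau$, and let $k'=X_\tau-z'$. Then $\|z'\|\le\frac14\|z\|+C_\tau\|W-h\|_\alpha$. By \eqref{split}, $\En(k')\le\En(v(\tau))+o(E)\le E/4$. Hence, for some $C_3\ge1$ independent of $C_\Ly$,
\[
\Ly(X_\tau)\le\tfrac14\En(k)+(C_3+2^{-A}C_\Ly)\|z\|^A+C_\Theta\Big(1+\int_0^\tau|h'|^2dt+\|W-h\|_\alpha^A\Big),
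\]
provided $C_\Theta$ is large in terms of $C_\Ly$. Take $C_\Ly=4C_3$ and minimize over $k$ and $h$. For $t\le\tau$, the decomposition $u=(u-\psi)+\psi$ and Step 2 give $\Ly(X_t)\le C_\tau E$. This is the second estimate.
\end{proof}

Let $\Theta_j$ be the value of $\Theta$ on the increments of $W$ over $[j\tau,(j+1)\tau]$. Iterating the proposition gives
\begin{equation}\label{iter}
\sup_{n\tau\le t\le(n+1)\tau}\Ly(X_t)\le C2^{-n}\Ly(x)+\Xi_n,\qquad\Xi_n=C\sum_{j=0}^n2^{j-n}\Theta_j .
\end{equation}
For Brownian $W$, fact (W2) shows that $\Theta$ has an exponential moment; this use of Borell's inequality is as in \cite{FO}. By convexity there is $c>0$ with $\sup_n\E e^{2c\Xi_n}<\infty$. Setting $U=e^{c\Ly}$, we obtain
\begin{equation}\label{U}
\big(\E\,U(X_t)^2\big)^{1/2}\le C\exp\big(C2^{-t/\tau}\Ly(x)\big).
\end{equation}

\section{The related control system}

\subsection{An adapted control}

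Solving a one-dimensional wave equation sideways is a classical way to control it; see \cite{Ci}, and \cite{Zu} for the dependence on the potential. We also need to know which part of the noise the control uses.

For a global solution $u$ and a large constant $C$, put
\[
\Gamma=\sup_{t\ge0}\ \theta^{t/2}\exp\big(C(1+|u(t)|_\infty)^{(p-1)/2}\big).
\]

\begin{lemma}\label{side}
Let $u$ be the solution with data $(x,W)$, where $x\in H$ and $W$ is locally $\alpha$-H\"older. Let $y\in H$ and $\eps=|y-x|$.

(i) There is a scalar control $h$ with $|h'(t)|\le\Gamma\eps\theta^{t/2}$ such that, if $\Gamma\eps\le1$,
\[
|X_t(y,W+(h,0))-X_t(x,W)|\le\Gamma\eps\theta^{t/2},\qquad t\ge0 .
\]

(ii) If $y-x\in K$, there is a scalar control $h$ with $|h'|_{L^2(0,\infty)}\le C\Gamma|y-x|_K$ such that, if $\Gamma\eps\le1$, the two states coincide for $t\ge3$.

In both cases $h$ on $[0,t]$ is a measurable function of $W_1$ and of $W_0$ on $[0,t]$.
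\end{lemma}

\begin{proof}
Let $\zeta$ be the free wave with data $(y-x,0)$, extended by zero to $t<0$. Let $[w]$ denote $w$ truncated to $[-1,1]$, and put
\[
\mathcal N(w)=1_{\{t\ge0\}}\big(F(u+[w])-F(u)\big).
\]
On a bounded region, $\mathcal N$ is Lipschitz in $w$ with constant $L\lesssim(1+\sup|u|)^{p-1}$.

First solve $\omega^0=-\Du\mathcal N(\zeta+\omega^0)$, and set $\omega^0=0$ for $t\le0$. Define $b(t)=\omega^0(t,1)$ for $t\le1$. By \eqref{duh}, $|b|+|b'|\le C\eps(1+L)\cosh\sqrt L$ on $[0,1]$. For $t\ge1$ put
\[
b(t)=-q(t)+(2-t)_+\big(b(1)+q(1)\big),
\]
where $q\equiv\mathfrak c(y-x)$ in case (i), and $q(t)=\zeta(t,1)$ in case (ii).

Let $\Delta(t,\xi)=\{(s,\xi'):\xi\le\xi'\le1,\ |s-t|\le\xi'-\xi\}$. On $\R\times[0,1]$, solve the following equation, which is of Volterra type in $\xi$:
\begin{equation}\label{volt}
\omega(t,\xi)=\frac{1+\gamma_1}2\,b(t+1-\xi)+\frac{1-\gamma_1}2\,b(t-1+\xi)+\frac12\iint_{\Delta(t,\xi)}\mathcal N(\zeta+\omega).
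\end{equation}
This is d'Alembert's formula for $\Box\omega=-\mathcal N(\zeta+\omega)$, with $\omega=b$ and $-\partial_\xi\omega=\gamma_1\partial_t\omega$ at $\xi=1$.

The region $\{t\le\xi\}$ contains $\Delta(t,\xi)$ for each of its points, and $\omega^0$ satisfies \eqref{volt} there. So $\omega=\omega^0$ on this region, and $\omega$ has zero initial state. Define $h$ by
\[
\sqrt{2\gamma_0T_0}\,h'(t)=\gamma_0\partial_t\omega(t,0)-\partial_\xi\omega(t,0),
\]
and let $w=\zeta+\omega$. If $|w|\le1$ everywhere, then $u+w$ is the solution with data $(y,W+(h,0))$.

The function $b$ uses $u$ only on $\{s\le\xi'\}$. The restriction of $h$ to $[0,t]$ uses only $b$ and the values of $u$ on $\{s-\xi'\le t\}$. The measurability statement thus follows from \eqref{speed}.

It remains to estimate $w$. Fix $t\ge0$ and let $\bar w(\xi)$ be the supremum of $|w|$ on the section of $\Delta(t,0)$ at $\xi$. Let $w_0$ bound, on $\Delta(t,0)$, the sum of $\zeta$ and the two terms of \eqref{volt} containing $b$. Then
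\[
\bar w(\xi)\le w_0+L\int_\xi^1(\xi'-\xi)\bar w(\xi')d\xi',\quad\text{and so}\quad\bar w\le w_0\cosh\sqrt L .
\]
For $t\le3$ we have $w_0\le C(\eps+\sup|b|)$. For $t\ge3$ we have $w_0\le C\theta^t\eps$ in case (i), by \eqref{decay}. In case (ii) we can take $w_0=0$ for $t\ge3$, because the terms containing $b$ then add up to $-\zeta$.

The triangle $\Delta(t,0)$ contains $\{t\}\times[0,1]$, and the first derivatives of the double integral in \eqref{volt} are bounded there by $CL\sup\bar w$. In case (ii) we also use $|\zeta(\cdot,1)|_{H^1(0,4)}\le C|y-x|_K$. The stated bounds follow, and so does $|w|\le\Gamma\eps$, once the constant in $\Gamma$ is large.
\end{proof}

\subsection{Global controllability}

A \emph{static state} is a pair $(e,0)$ with $e''=F(e)$ on $[0,1]$; we denote it by $e$. It is a constant solution for a suitable control linear in time. It is an \emph{equilibrium} if $e'(0)=e'(1)=0$, that is, if this control is zero. Part (i) below uses dissipation, reversibility and connectedness, as in Joly and Laurent \cite{JL}.

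\begin{proposition}\label{global}
(i) Any $k\in K$ can be steered to any $k'\in K$ in finite time.

(ii) Let $e$ be a static state and $R>0$. There is $C$ such that, whenever $\|x\|\le R$, some control $h$ satisfies
\[
|X_t(x,h)-e|\le C\theta^{t/2},\qquad\int_t^{t+1}|h'|^2ds\le C,\qquad t\ge0 .
\]
\end{proposition}

\begin{proof}
(i) Write $k\to k'$ if $k$ can be steered to $k'$. We first show that $k\to e$ for some equilibrium $e$. With zero control the energy decreases and $\int_0^\infty|\partial_tu(t,0)|^2dt<\infty$. Choose $t_n\to\infty$ such that $X_{t_n}$ converges in $H_0$ to an element of $K$. Let $u^\infty$ be the uncontrolled solution starting from this limit.

Then $u^\infty(t,0)$ is constant, and so $\partial_\xi u^\infty(t,0)=0$. Thus $u^\infty$ and its time translates have the same Cauchy data on $\xi=0$. By uniqueness for the mirror image of \eqref{volt}, $u^\infty$ is an equilibrium $e$ for $t\ge1$. Hence $X_{t_n+1}\to e$ in $H_0$, and Lemma \ref{side}(ii) gives $k\to e$.

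Time reversal preserves finite energy solutions of $\Box u=-F(u)$ and fixes equilibria. So $\to$ is an equivalence relation on equilibria, and for every $k$ there is an equilibrium $\tilde e$ with $\tilde e\to k$. All equilibria reachable from $k$ are reachable from $\tilde e$, and so form a single class. By Lemma \ref{side}(ii) this class is a locally constant function of $k\in K$. Since $K$ is connected, there is only one class. This proves (i).

(ii) With zero control, $u$ is bounded, by \eqref{iter}. By \eqref{decay} and Duhamel's formula, $X_t$ is the sum of a term tending to zero in $H_0$ and a term bounded in $K$. So it has a limit point in $K$. By (i) and continuity, $x$ can be steered into the open ball $\{|\cdot-e|<1/\Gamma\}$, where $\Gamma$ refers to the constant solution $e$.

The same control works near $x$. By compactness, finitely many controls suffice for $\{\|x\|\le R\}$. Once the ball is reached, we continue with Lemma \ref{side}(i).
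\end{proof}

\subsection{Regularizing properties of the transition semigroup}

\begin{proposition}\label{smooth}
(i) For $x\in H$, $k\in K$, $t\ge3$ and bounded Borel $\Phi$,
\[
|P_t\Phi(x+k)-P_t\Phi(x)|\le C\,U(x)^{1/2}\,|\Phi|_\infty\,|k|_K .
\]
(ii) Let $x,y\in H$ and $\eps=|x-y|$. On some probability space there are solutions $X,Y$ starting from $x,y$, and a random variable $\Gamma$ with $\E\Gamma^2\le CU(x)$, such that
\[
\P\big(|X_t-Y_t|\le\Gamma\eps\theta^{t/2}\text{ for all }t\ge0\big)\ge1-C\eps\,U(x)^{1/2}.
\]
\end{proposition}

\begin{proof}
By \eqref{Lbounds}, the exponent in the definition of $\Gamma$ is at most $C\Ly(X_t)^{(p-1)/(p+3)}$. For any $\delta>0$ this is at most $\delta\Ly(X_t)+C_\delta$. Bounding the supremum by a sum over the intervals $[n\tau,(n+1)\tau]$ and using \eqref{iter}, we get $\E\Gamma^2\le CU(x)$.

Take $h$ from Lemma \ref{side}(i) and apply (W3) conditionally on $W_1$. The laws of $W+(h,0)$ and $W$ are at total variation distance at most $C\eps U(x)^{1/2}$. So, on an extension of the probability space, there is a Brownian motion $\tilde W$ which equals $W+(h,0)$ outside an event of at most that probability. Also $\P(\Gamma\eps>1)\le\eps\E\Gamma$. Taking $Y=X(y,\tilde W)$ proves (ii). The same argument with Lemma \ref{side}(ii) proves (i).
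\end{proof}

\section{Existence, uniqueness and exponential mixing}

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}. Then $(P_t)$ has a unique invariant probability measure $\mu$ on $H$, and $\mu(U)<\infty$. There is $\lambda>0$ with the following property. For every $m\ge0$ there is $C$ such that
\begin{equation}\label{mix}
|P_t\Phi(x)-\mu(\Phi)|\le C(1+\|x\|)^Ce^{-\lambda t},\qquad x\in H,\ t\ge0,
\end{equation}
whenever $|\Phi(x)-\Phi(y)|\le|x-y|\,(1+|x|+|y|)^m$ for all $x,y\in H$.
\end{theorem}

\begin{proof}
By \eqref{Lbounds} and \eqref{U}, the laws of $X_t$ are tight in $H$. The Krylov--Bogoliubov theorem gives an invariant measure. For large $t$, \eqref{U} gives $(P_tU^2)^{1/2}\le CU^{1/2}$. Put $Z(x,y)=U(x)+U(y)$. Then, for all large $t$ and every coupling,
\begin{equation}\label{Z}
\E Z(X_t,Y_t)\le\tfrac14Z(x,y)+C_*,
\end{equation}
with $C_*$ independent of $t$. In particular every invariant probability measure integrates $U$.

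We now follow the weak Harris argument of Hairer, Mattingly and Scheutzow \cite{HMS}; see also \cite{BKS}. Let
\[
d(x,y)=1\wedge\big(\Lambda|x-y|\,Z(x,y)\big).
\]
For large $t$, Proposition \ref{smooth}(ii) and the Cauchy--Schwarz inequality give a coupling with
\[
\E d(X_t,Y_t)\le C\big(\Lambda^{-1}+\theta^{t/2}\big)\Lambda|x-y|\,Z(x,y).
\]
Fix $\Lambda\ge1$ and $t_0$ so that, for all $t\ge t_0$, \eqref{Z} holds and the last bound is at most $\frac14d(x,y)$ whenever $d(x,y)<1$.

The set $\{U\le4C_*\}$ lies in a H\"older ball $\mathcal B$. Fix a static state $e$, and for $x\in\mathcal B$ let $h^x$ be the control of Proposition \ref{global}(ii). If the initial state is in $\mathcal B$ and $\|W-h^x\|_\alpha\le1$ on $[0,t+\tau]$, then \eqref{iter} gives $U(X_t)\le\bar U$, with $\bar U$ independent of $t$ and $x$.

Let $\delta=1/(8\Lambda\bar U)$, and fix $t_*\ge t_0$ such that $|X_{t_*}(x,h^x)-e|<\delta$ for all $x\in\mathcal B$. By continuity in $(x,W)$, compactness of $\mathcal B$ and (W1),
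\[
\inf_{x\in\mathcal B}\P\big(|X_{t_*}-e|<\delta,\ U(X_{t_*})\le\bar U\big)>0 .
\]
So there is $p_0>0$ such that independent solutions satisfy $\E d(X_{t_*},Y_{t_*})\le1-p_0$ whenever $Z(x,y)\le4C_*$.

Put $\tilde d=(d\,(1+\epsilon Z))^{1/2}$ with $\epsilon=p_0/(2C_*)$. By the Cauchy--Schwarz inequality and \eqref{Z}, for $x\ne y$ there is a coupling for which
\[
\Big(\frac{\E\tilde d(X_{t_*},Y_{t_*})}{\tilde d(x,y)}\Big)^2\le
\begin{cases}
1/2&\text{if }d<1,\\
(1+p_0)/(1+2p_0)&\text{if }d=1,\ Z>4C_*,\\
(1-p_0)(1+p_0)&\text{if }d=1,\ Z\le4C_* .
\end{cases}
\]
Hence $P_{t_*}$ contracts the seminorm $\sup_{x\ne y}|\Phi(x)-\Phi(y)|/\tilde d(x,y)$ by a factor $\vartheta<1$. For $\Phi$ as in the statement, this seminorm is bounded in terms of $m$. Integrating in $y$ against any invariant measure $\mu$, we get
\[
|P_{lt_*}\Phi(x)-\mu(\Phi)|\le C\vartheta^l\,U(x)^{1/2},\qquad l=0,1,\dots
\]
This proves uniqueness.

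Finally, let $t_x=\tau\log_2\Ly(x)$. By \eqref{U}, $P_sU(x)\le C$ for $s\ge t_x$. For $t\ge t_x$, write $t=s+lt_*$ with $t_x\le s<t_x+t_*$. The left side of \eqref{mix} is then at most $C\vartheta^l$. For $t\le t_x$ it is at most $C\Ly(x)^{m+1}$, by \eqref{iter}. Together with \eqref{Lbounds}, this gives \eqref{mix} with $e^{-\lambda t_*}=\vartheta$.
\end{proof}

\section{The heat current in the steady state}

Put $\beta_i=1/T_i$. Let $\mu_0$ be the $\sigma$-finite measure on $H$ under which $x_1(0)$ has Lebesgue distribution and the increments of the profiles $f,g$ are independent Brownian motions with variances $T_0/2$ and $T_1/2$. Define the probability measure
\[
\rho(dx)\ \propto\ \exp\Big(-\frac{\beta_0+\beta_1}2\int_0^1V(x_1)d\xi\Big)\mu_0(dx).
\]
All moments of $\|x\|$ are finite under $\rho$. For $T_0=T_1$, it is the Gibbs measure. The energy current of the wave equation is $-\partial_tu\,\partial_\xi u=\frac14((R^+)^2-(R^-)^2)$.

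\begin{theorem}\label{current}
Assume Hypothesis \ref{hyp}.

(i) If $T_0=T_1$, then $\mu=\rho$.

(ii) Let $\delta^n_j$ denote the increment over $[(j-1)2^{-n},j2^{-n}]$. For $\mu$-almost every $x$,
\[
-\lim_{n\to\infty}\sum_{j=1}^{2^n}\delta_j^nx_1\;\delta_j^nx_2=\frac{2\gamma_0\gamma_1\,(T_0-T_1)}{(\gamma_0+\gamma_1)(1+\gamma_0\gamma_1)} .
\]
In particular, if $T_0\ne T_1$, then $\mu$ is singular with respect to every Gibbs measure.

(iii) Let $\gamma_0=\gamma_1=1$ and $T_0\ne T_1$. Let $u$ be the stationary solution on $\R\times[0,1]$, and let $u_N=\chi_N*u$. Then, for every $\xi\in[0,1]$,
\[
-\E\big[\partial_tu_N\,\partial_\xi u_N\big](0,\xi)=\frac{T_0-T_1}2\,N\int_\R\chi^2dt-\mathcal J+O(N^{-1/2}),
\]
where
\[
\mathcal J=\frac12\int\big(V(x_1(0))-V(x_1(1))\big)\mu(dx),\qquad(T_0-T_1)\,\mathcal J>0 .
\]
\end{theorem}

\begin{proof}
Set
\begin{equation}\label{Sigma}
G(x)=\frac{\beta_1-\beta_0}2\big(V(x_1(0))-V(x_1(1))\big),\qquad\Sigma_t=\int_0^tG(X_s)ds .
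\end{equation}

(i) Here $\Sigma=0$, so Lemma \ref{fluct} gives $\rho P_1\le\rho$. Both are probability measures, hence they are equal. By \eqref{mix}, $\rho=\mu$.

(ii) Take the stationary solution and work modulo constants in the first component. Decompose $X_0$ into $S_tX_{-t}$, the Duhamel term on $[-t,0]$, and the free wave generated by the noise on $[-t,0]$. Let $t\to\infty$. By \eqref{decay} and $\mu(U)<\infty$, the first term tends to zero in probability and the second converges in $K$.

By \eqref{prof}, the third converges to a state whose profile $f$ has, on $[-1,0]$, the increments
\[
df(s)=\sum_{j\ge0}r^j\big(\sigma_0\,dW_0(s-2j)+r_0\sigma_1\,dW_1(s-2j-1)\big).
\]
So $f$ is a Brownian motion with variance $(\sigma_0^2+r_0^2\sigma_1^2)/(1-r^2)$. Likewise $g$ has variance $(\sigma_1^2+r_1^2\sigma_0^2)/(1-r^2)$. Elements of $K$ do not affect quadratic variations. The limit in (ii) is the difference of the two variances, which is the stated number. Under a Gibbs measure the limit is zero.

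(iii) \emph{Step 1: the expansion.} Since $r_0=r_1=0$, we have
\[
R^+(t,\xi)=2\sigma_0\dot W_0(t-\xi)-\int_0^\xi F(u(t-\xi+\xi',\xi'))d\xi',
\]
and similarly for $R^-$. So $R_N^\pm=\chi_N*R^\pm$ is $O(N^{1/2})$ in $L^2(\Omega)$, and $u(t+s,\xi)-u(t,\xi)$ is $O(|s|^{1/2})$ in every $L^q(\Omega)$, $q<\infty$.

Expand $F(u(t-s,\xi))$ around $u_N(t,\xi)$ and integrate against $\chi_N(s)$, as in \cite{CET}. The linear term vanishes, so $\chi_N*F(u)-F(u_N)$ is $O(N^{-1})$ in $L^2(\Omega)$. By \eqref{riem},
\[
(\partial_t\pm\partial_\xi)\tfrac14(R_N^\pm)^2=-\tfrac12(\partial_t\mp\partial_\xi)V(u_N)+O(N^{-1/2})\quad\text{in }L^1(\Omega).
\]
By stationarity, $\frac14\E(R^\pm_N)^2-\frac12\E V(u_N)$ is independent of $\xi$ up to $O(N^{-1/2})$. Now $\frac14\E(R^+_N)^2=\frac12T_0N\int\chi^2$ at $\xi=0$, and $\frac14\E(R^-_N)^2=\frac12T_1N\int\chi^2$ at $\xi=1$. Subtracting gives the expansion.

\emph{Step 2: the sign.} We must show that $\mu(G)=(\beta_1-\beta_0)\mathcal J$ is positive. Start the process from $\rho$. Lemma \ref{fluct} gives $\E e^{-\Sigma_n}\le1$. Hence $\E\Sigma_n\ge0$ and $\E\Sigma_n^-\le1$. By \eqref{mix}, $\E\Sigma_n-n\mu(G)$ is bounded. So $\mu(G)\ge0$.

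\emph{Step 3: strictness.} Suppose $\mu(G)=0$. Then $\E|\Sigma_n|$ is bounded. By \eqref{mix} and \eqref{iter}, the function $\Psi=\int_0^\infty P_tG\,dt$ grows at most polynomially in $\|x\|$ and is continuous on H\"older balls. The martingale
\[
M_n=\Sigma_n+\Psi(X_n)-\Psi(X_0)
\]
is bounded in $L^1$, so it converges almost surely.

Let $\Phi(x)$ be the expectation of $1\wedge|M_1|$ for the solution starting at $x$. Then $\rho P_n(\Phi)\to0$. The function $\Phi$ is bounded and continuous on H\"older balls. The measures $\rho P_n$ converge weakly to $\mu$ and are uniformly concentrated on such balls. Hence $\mu(\Phi)=0$.

It follows that, for some $x\in H$, almost surely $M_n=0$ for all $n$. By (W1) and continuity, this remains true when $W$ is replaced by any control.

Choose a static state $e$ with $V(e(0))\ne V(e(1))$. One is obtained by minimizing $\int(\frac12(e')^2+V(e))$ with prescribed end values. Use the control of Proposition \ref{global}(ii). Then $\Sigma_n/n\to G(e)\ne0$, while $\Psi(X_n)$ is bounded by \eqref{iter}. This contradicts $M_n=0$.
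\end{proof}

\appendix
\section{Appendix: a fluctuation inequality}

The next lemma is a version for fields of the exchange fluctuation relation of Jarzynski and W\'ojcik \cite{JW}. As in their argument, it comes from Liouville's theorem, applied here on a lattice.

\begin{lemma}\label{fluct}
Suppose that $T_0=T_1$, or that $\gamma_0=\gamma_1=1$. Let $\Sigma$ be given by \eqref{Sigma}. For every integer $t\ge1$ and every bounded continuous $\Phi\ge0$ on $H_0$,
\[
\int\E\big[\Phi(X_t(x,W))\,e^{-\Sigma_t}\big]\rho(dx)\le\rho(\Phi).
\]
\end{lemma}

\begin{proof}
\emph{The scheme.} Let $n$ be even and $\delta=1/n$. We define values $Y^l_j$ at the points $(l\delta,j\delta)$ with $l\ge0$, $0\le j\le n$ and $l+j$ even. For $l=0,1$ they are the values of the free wave, and depend only on $x$. In the interior we set
\[
Y_j^{l+1}=Y^l_{j-1}+Y^l_{j+1}-Y_j^{l-1}-\delta^2F\big(\tfrac12(Y^l_{j-1}+Y^l_{j+1})\big).
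\]
Denote increments along edges of direction $(\delta,-\delta)$ by $a$, and along edges of direction $(\delta,\delta)$ by $b$. The update replaces the lower edges $a,b$ of a diamond by the upper edges
\[
a'=a-\delta^2F(\bar Y),\qquad b'=b-\delta^2F(\bar Y),
\]
where $\bar Y$ is the mean of the two lateral values.

At $j=0$, the lower edge $b$ of a boundary triangle is replaced by
\[
a'=r_0b+(1-r_0^2)^{1/2}s^{in},\quad\text{and we record}\quad s^{out}=(1-r_0^2)^{1/2}b-r_0s^{in}.
\]
Here $s^{in}$ is $(T_0/2)^{1/2}$ times the increment of $W_0$ over the corresponding interval of length $2\delta$. The rule at $j=n$ is the mirror image.

The values on levels $l$ and $l+1$ form a zigzag. For even $l$ it defines a state $X^\delta_{l\delta}\in H_0$, whose profiles are piecewise linear with increments $a$ and $b$, and whose first component at $\xi=0$ is $Y^l_0$. Each update has Jacobian $\pm1$. So the map from the initial zigzag and the variables $s^{in}$ to the final zigzag and the variables $s^{out}$ is a bijection preserving Lebesgue measure.

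\emph{Convergence.} Fix $x\in H$ and $W\in C^\alpha$. Replace $F$ by a bounded Lipschitz function which agrees with it near the range of $u$ on $[0,t]$. For $F=0$ the scheme reproduces the free wave $\psi$ exactly, by \eqref{prof}. An edge increment is modified by $O(\delta^2)$ in each of $O(1/\delta)$ steps. So it differs from the corresponding increment of $\psi$ by $O(\delta)$, and is $O(\delta^\alpha)$.

The difference $Y-\psi$ is a Riemann sum for $-\Du F(Y)$, the kernel of $\Du$ being bounded and piecewise constant. Gronwall's lemma gives $Y\to u$ uniformly on $[0,t]$. Hence the modification of $F$ is not seen for small $\delta$. Summing the corrections along characteristics also gives $X_t^\delta\to X_t$ in $H_0$.

\emph{The action.} Give the two kinds of edges the actions
\[
\frac{\beta_0a^2}{2\delta}+\beta_1\delta\,V(Y^{mid}),\qquad\frac{\beta_1b^2}{2\delta}+\beta_0\delta\,V(Y^{mid}),
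\]
where $Y^{mid}$ is the mean of the end values of the edge. At the end $\xi=i$, give $s^{in}$ the action $\beta_i(s^{in})^2/2\delta$, and give $s^{out}$ the action $\beta_{1-i}(s^{out})^2/2\delta$. Let $\Sigma^\delta$ be the total final action minus the total initial action.

In a diamond, the term $\beta_0a^2/2\delta$ changes by $-\beta_0\delta aF(\bar Y)+O(\delta^3)$. The value $Y^{mid}$ of the $b$-edge moves from $\bar Y-a/2$ to $\bar Y+a'/2$. So the potential term of that edge changes by $\beta_0\delta aF(\bar Y)+O(\delta^{1+3\alpha})$. The main terms cancel, and the same happens for the terms in $\beta_1$. There are $O(\delta^{-2})$ diamonds and $\alpha>\frac13$, so their total contribution tends to zero.

In a boundary triangle the quadratic terms are conserved exactly, because $\beta_0=\beta_1$ or $r_0=r_1=0$. The potential term changes by $(\beta_1-\beta_0)\delta\,V(u(\cdot,0))+o(\delta)$ on the left, and by $(\beta_0-\beta_1)\delta\,V(u(\cdot,1))+o(\delta)$ on the right. There is one triangle on each side per time $2\delta$. Therefore $\Sigma^\delta\to\Sigma_t$.

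\emph{Conclusion.} Let $V^\delta(x)$ be the potential part of the action of the initial zigzag. Under $\mu_0\otimes\P$, the initial zigzag and the variables $s^{in}$ have density proportional to the exponential of minus their quadratic action. The Gaussian integrals over all the $s^{in}$ and over all the $s^{out}$ are equal. Changing variables, we obtain
\[
\int\E\big[\Phi(X_t^\delta)\,e^{-\Sigma^\delta}\big]e^{-V^\delta}d\mu_0=\int\Phi(X_0^\delta)\,e^{-V^\delta}d\mu_0 .
\]
We have $V^\delta\to\frac12(\beta_0+\beta_1)\int V(x_1)$, and $V^\delta\ge c\,(|x_1(0)|-\operatorname{osc}f-\operatorname{osc}g)_+^{p+1}$ for some $c>0$. Dominated convergence on the right and Fatou's lemma on the left give the result.
\end{proof}

\end{document}
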